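# Higher homotopy excision and the Goodwillie tower for motivic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic zero, we prove a higher homotopy excision theorem for $\mathbb P^1$-suspension. We show that a simply connected motivic space of weight at least two is the limit of a natural tower beginning with its $\mathbb P^1$-stabilization. We identify every layer as the infinite $\mathbb P^1$-loop space of a motivic extended power with coefficients in the dual of a partition complex.

## 1. Introduction

Goodwillie's higher homotopy excision theorem [G2], and its analog for structured ring spectra due to Ching and Harper [CH], make the Taylor tower of the identity converge. They thereby reduce unstable questions to a sequence of stable ones. Following Dundas–Röndigs–Østvær [DRØ], Ching and Harper point to motivic homotopy theory as a setting where such a calculus is wanted [CH, 1.13].

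Ordinary cubes see only the simplicial circle. They lead to a tower whose layers are $S^1$-spectra, whereas the computations of motivic stable homotopy theory take place in $\mathbb P^1$-spectra. For $\mathbb P^1$, the first-order estimate is the Freudenthal theorem of Asok–Bachmann–Hopkins [ABH]. This paper proves the estimates of all orders and computes the resulting tower.

**Basic Assumption 1.1.** The ground field $k$ has characteristic zero, and a *field* is a finitely generated extension of $k$. We work with $\infty$-categories. We write $S^E=E/(E\smallsetminus0)$ for the Thom space of a vector bundle, and $\mathbb T=S^{\mathbb A^1}\simeq\mathbb P^1$. The symbols $\Sigma^\infty$ and $\Omega^\infty$ refer to $\mathbb P^1$-spectra, and $Q=\Omega^\infty\Sigma^\infty$.

**Remark 1.2.** An object is *$m$-connective* if its Nisnevich homotopy sheaves vanish below degree $m$. A map is *$m$-connected* if all its stalkwise fibers are $m$-connective. Let $\langle a,w\rangle$ be the class of motivic $S^1$-spectra generated under colimits and extensions by the $\Sigma^a\mathbb T^w\wedge Y_+$ with $Y$ smooth. Its members are $(a+w)$-connective.

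For $s\ge e\ge2$, a pointed motivic space has *type $(s,e)$* if it is $s$-connective and its $S^1$-suspension spectrum lies in $\langle s-e,e\rangle$. If $p-q\geq 2$ and $q\geq 2$, every weakly $S^{p,q}$-cellular space in the sense of [ABH] has type $(p-q,\min(p-q,q))$. For example, $\mathbb A^d\smallsetminus0$ has type $(d-1,d-1)$ for $d\ge3$, and $\mathbb T^u\wedge X$ has type $(u,u)$ for every $X$ and every $u\ge2$.

For $I\subset\{1,\dots,n+1\}$, let $\pi_I\colon \mathrm{Fl}_I\to\operatorname{Spec}k$ be the variety of flags in $k^{n+1}$ with set of dimensions $I$. Let $U_I$ be its largest tautological subbundle, with $U_\emptyset=0$. The *flag cube* of a pointed motivic space $X$ is the $(n+1)$-cube of section spaces
$$\mathcal X_I=\pi_{I*}(S^{U_I}\wedge X).$$
For $n=1$ it is the square
$$\begin{array}{ccc}
X&\longrightarrow&\mathbb T^2\wedge X\\
\downarrow&&\downarrow\\
\Gamma(\mathbb P^1,S^{\mathcal O(-1)}\wedge X)&\longrightarrow&\operatorname{Map}(\mathbb P^1,\mathbb T^2\wedge X).
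\end{array}$$

**Theorem 1.3 (Higher homotopy excision for $\mathbb P^1$-suspension).** *If $X$ has type $(s,e)$, then its flag $(n+1)$-cube is $(s+n(e-1))$-cartesian. That is, the map $X\to\lim_{I\ne\emptyset}\mathcal X_I$ is $(s+n(e-1))$-connected.*

When $e=s$, this is the number that Goodwillie obtains for the strongly cocartesian cube generated by $n+1$ copies of $X\to *$. Iterating the flag construction produces spaces $P_nX$ under $X$ (Definition 3.1). The next two theorems are our main results.

**Theorem 1.4 (Convergence of the motivic Goodwillie tower).** *For every pointed motivic space $X$ over $k$, the $P_nX$ form a natural tower*
$$X\to\cdots\to P_nX\to P_{n-1}X\to\cdots\to P_1X\simeq\Omega^\infty\Sigma^\infty X.$$
*If $X$ has type $(s,e)$, then $X\to P_nX$ is $(s+n(e-1))$-connected, and $X\simeq\lim_nP_nX$.*

Let $Z\to S$ be finite étale of degree $n\geq 2$. The partitions of $Z$ form a finite étale poset over $S$. Let $K_Z$ be its nerve modulo the chains that do not contain both extreme partitions, and let $\partial_Z$ be the Spanier–Whitehead dual of $K_Z$.

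As $Z$ varies, the spectra $\partial_Z$ and the norms $X^{\wedge Z}$ define objects $\partial_n$ and $X^{\wedge n}$ over the étale classifying stack $B_{\text{ét}}\Sigma_n$. We write $(-)_{\mathbf h\Sigma_n}$ for *geometric* homotopy orbits, the motivic colimit over this stack [BEH].

**Theorem 1.5 (Layers of the motivic Goodwillie tower).** *For every pointed motivic space $X$ over $k$ and every $n\ge2$, the fiber of $P_nX\to P_{n-1}X$ is naturally equivalent to $\Omega^\infty\mathbb D_nX$, where*
$$\mathbb D_nX=(\partial_n\wedge X^{\wedge n})_{\mathbf h\Sigma_n}\in \mathrm{SH}(k).$$

For instance, $\mathbb D_2X$ is the desuspension of the second motivic extended power of $\Sigma^\infty X$. The theorems hold integrally, and $k$ may be formally real. Put $\mathbb D_1X=\Sigma^\infty X$.

**Corollary 1.6.** *Let $X$ have type $(s,e)$. There is a convergent spectral sequence of sheaves*
$$E^1_{n,i}=\pi_{i,0}(\mathbb D_nX)\Longrightarrow\pi_i(X),$$
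*with $E^1_{n,i}=0$ for $i<s+(n-1)(e-1)$. Its first page depends only on the $\mathbb P^1$-suspension spectrum of $X$. If $Y$ is smooth of dimension less than $s+n(e-1)$, then $[Y,X]\cong[Y,P_nX]$.*

**Remark 1.7 (Earlier work).** The case $n=1$ of Theorem 1.4 is the connectivity part of the theorem of [ABH], which we use as an input. Asok–Fasel [AF] saw evidence for a metastable range for $\mathbb A^d\smallsetminus 0$, and the metastable range for simplicial suspension is treated in [AWW].

Theorem 1.5 is the motivic counterpart of the theorem of Johnson [J] and Arone–Mahowald [AM]. Dotto [D] has an equivariant counterpart. The flag cube is an algebraic version of the construction in Weiss's orthogonal calculus, and Proposition 3.3 adapts the estimate in his erratum [W]. See [BE] for the relation between the two topological calculi. Resolving the identity by iterated stabilization goes back to [AK].

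**Remark 1.8 (The hypotheses).** Some condition on weight is necessary, since the Freudenthal theorem fails for simplicial spheres [ABH]. We make no claim in weight one or in positive characteristic.

### 1.9. Organization of the paper

Section 2 collects the results that we quote. Section 3 first computes the tower of a norm functor. The central step is Proposition 3.9, which uses framed correspondences to build $\mathbb P^1$-stabilization out of norms along finite *étale* maps. Theorems 1.4 and 1.3 follow by resolving the identity in terms of such functors. The same resolution reduces Theorem 1.5 to the contractibility of certain posets of partitions.

## 2. Preliminaries

**Definition 2.1.** A *base* is a separated regular scheme essentially of finite type over $k$. A *morphism of bases* is an essentially smooth $k$-morphism. Smooth schemes over a base may be taken quasi-projective. Over a base $S$ we have pointed motivic spaces, $S^1$-spectra and $\mathbb P^1$-spectra, with adjunctions
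$$\Sigma_s^\infty\colon \mathrm{Spc}_*(S)\rightleftarrows \mathrm{SH}^s(S):\Omega_s^\infty,\qquad \sigma\colon \mathrm{SH}^s(S)\rightleftarrows \mathrm{SH}(S):\omega .$$
We omit pullback functors from the notation. For a smooth $S$-scheme $B$, we write $B_\sharp$ for the left adjoint of pullback to $B$.

**Proposition 2.2 (Standard facts).**

(a) *Pullback along morphisms of bases commutes with colimits, finite limits, motivic localization $L_{\rm mot}$, $\Omega_s^\infty$, $\omega$, and with $f_\sharp$ and $f_*$ for smooth $f$. Finite limits and the functors $\Omega^\infty_s$, $\omega$, $\Omega_{\mathbb T}$, $f_*$ preserve filtered colimits. Those between stable categories therefore preserve all colimits.*

(b) *An $m$-connected map of Nisnevich sheaves induces an $(m-d)$-connected map on sections over a scheme of dimension $d$.*

(c) *Over a field, $L_{\rm mot}$ preserves connectivity of sheaves of spaces and of spectra, and it preserves fiber sequences with simply connected base. The functors $\sigma$ and $\omega$ preserve connectivity for the homotopy $t$-structures. A motivic space is $m$-connective if its sections over all fields are.*

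(d) *A map in $\mathrm{SH}(S)$ is an equivalence if it is one at every point of $S$. For $f$ smooth and projective, $f_*$ on $\mathrm{SH}$ is $f_\sharp$ twisted by the negative tangent bundle. In particular it satisfies the projection formula and commutes with the functors $B_\sharp$.*

(e) *For $f$ finite étale there are symmetric monoidal norms $f_\otimes$ on $\mathrm{Spc}_*$ and $\mathrm{SH}$, compatible with $\Sigma^\infty$ and base change. They extend Weil restriction, preserve sifted colimits, send $S^E$ to $S^{f_*E}$, and preserve very effective spectra. The functor $f_*$ on $\mathrm{Spc}_*$ preserves sifted colimits and connectivity.*

See [MV] and [H1, Appendix A] for (a), [CM, §3] for (b), [M1] and [M2, §6] for (c), [A] and [H2] for (d), and [BH, §§2–4, 13] for (e).

Let $O(S^{p,q})$ be the class of weakly $S^{p,q}$-cellular spaces, generated by the $S^{p,q}\wedge Y_+$ under colimits and cofiber extensions.

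**Theorem 2.3 ([ABH, Theorem 1]).** *Over a field of characteristic zero, let $X\in O(S^{p,q})$ with $p-q\ge2$ and $q\ge2$. Then the fiber of $X\to\Omega_{\mathbb T}\Sigma_{\mathbb T}X$ lies in $O(S^{a,2q})$, where $a=\min(2p-1,\,p+2q-1)$.*

**Definition 2.4.** Let $\mathcal C$ be $\mathrm{Spc}_*$, $\mathrm{SH}^s$ or $\mathrm{SH}$. A *motivic functor* is a family of functors $\mathrm{Spc}_*(S)\to\mathcal C(S)$, natural in the base $S$. Colimits and finite limits of motivic functors are formed objectwise.

A map of motivic functors is a *weak equivalence* if it is an equivalence at every object over every field. It is then an equivalence at every object that is Zariski locally pulled back from a field.

A spectrum-valued motivic functor is *built from* a given collection if it lies in the closure of that collection under colimits, extensions and weak equivalences. Desuspension is not allowed.

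Let $\mathrm{Corr}^{\rm fr}_S(Y',Y)$ be the $E_\infty$-space of spans $Y'\leftarrow Z\to Y$ in which $Z\to Y'$ is finite syntomic, together with a trivialization of its cotangent complex in $K$-theory. Write $B^\infty$ for the connective spectrum of an $E_\infty$-space.

**Theorem 2.5 ([GP], [EHKSY, §3]).** *The assignment $Y_+\mapsto L_{\rm mot}B^\infty\mathrm{Corr}^{\rm fr}_S(-,Y)$ extends to a colimit-preserving motivic functor $\mathrm{Spc}_*\to\mathrm{SH}^s$, which is weakly equivalent to $\omega\Sigma^\infty$.*

The extension is the free framed $S^1$-spectrum. It and $\omega\Sigma^\infty$ both map to the $S^1$-spectrum underlying the free framed $\mathbb P^1$-spectrum. Over a field these maps are equivalences, by the cancellation and reconstruction theorems of [EHKSY].

**Definition 2.6.** For $f\colon Z\to B$ finite étale, put $X^{\wedge Z}=f_\otimes f^*X$. A *norm functor of degree $d\geq 1$* is a motivic functor
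$$N_{Z/B}(X)=B_\sharp X^{\wedge Z},$$
where $B$ is a smooth $k$-scheme and $Z\to B$ is finite étale of degree $d$.

Thus $N_{Z/B}(Y_+)=\mathrm{Hom}_B(Z,Y)_+$, where $\mathrm{Hom}_B(Z,Y)$ classifies a point $b$ of $B$ together with a map $Z_b\to Y$. This description shows that $N_{Z'/B'}\circ N_{Z/B}$ is a norm functor over $\mathrm{Hom}_{B'}(Z',B)$, whose degree is the product of the two degrees.

**Remark 2.7.** The category $\mathrm{Spc}_*(S)$ is a localization of the sifted cocompletion of the category of schemes $Y_+$ and pointed maps [BH, §2]. For functors that preserve sifted colimits, we may therefore construct equivalences, filtrations and colimit presentations on the $Y_+$, provided they are natural in pointed maps and in $S$. Any spectrum-valued term assembled in this way from norm functors inverts motivic equivalences, because norm functors do.

**Definition 2.8.** A *ranked poset* over $S$ is a partially ordered smooth $S$-scheme $P$ with a strictly increasing, locally constant rank function to a finite set $W\subset\mathbb N$. For $I\subset W$, let $P_I$ be the scheme of chains with set of ranks $I$, so that $P_\emptyset=S$. We require the forgetful maps $P_J\to P_I$ to be smooth.

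The *realization* is $|P|=\operatorname{colim}_{I\ne\emptyset}P_I$. Before localization, its value on a connected scheme is the order complex of an ordinary poset. Hence comparable monotone maps induce homotopic maps, and $|P|$ is contractible if $P$ has a least or greatest element.

A *diagram* $M$ on $P$ with an initial element adjoined consists of objects $M_I\in\mathcal C(P_I)$ and coherent maps from the pullback of $M_I$ to $M_J$ for $I\subset J$. Here $M_I$ is the value at the last element of the chain, and $M_\emptyset$ is the value at the initial element. Pushing forward to $S$ gives a $W$-cube, whose total fiber we denote by $\operatorname{tfib}M$.

**Definition 2.9.** Let $\mathfrak B=B_{\text{ét}}\Sigma_n$. The category $\mathrm{SH}(\mathfrak B)$ is the limit of the $\mathrm{SH}(S)$ over pairs $(S,Z)$, where $S$ is smooth and $Z\to S$ is finite étale of degree $n$. The left adjoint of $\mathrm{SH}(k)\to\mathrm{SH}(\mathfrak B)$ is
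$$M_{\mathbf h\Sigma_n}=\operatorname{colim}_{(S,Z)}S_\sharp M_{(S,Z)}.$$

The limit is unchanged if only smooth morphisms of pairs are allowed. Indeed, $\mathrm{GL}_n/\Sigma_n\to\mathfrak B$ has sections Zariski locally on every scheme over $\mathfrak B$, so both limits are computed from the face maps of its Čech nerve, which are smooth. Consequently, constructions compatible with smooth base change define objects over $\mathfrak B$. By spreading out, these objects can be pulled back to any base with a cover of degree $n$.

**Proposition 2.10.** *A map in $\mathrm{SH}(\mathfrak B)$ is an equivalence if it is one at every pair $(\operatorname{Spec}\kappa,Z)$ with $\kappa$ a field.*

*Proof.* It suffices to check stalks of homotopy sheaves. Let $y$ be a point of a smooth scheme $Y$ with a cover $Z$. The henselization of $Y$ at $y$ contains a coefficient field $\kappa(y)$, and its cover is pulled back from $Z_y$. These data descend to some Nisnevich neighborhood of the local scheme at $y$. That neighborhood is essentially smooth over $\kappa(y)$, and on it our map is pulled back from $(\operatorname{Spec}\kappa(y),Z_y)$. ∎

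## 3. Homotopical Analysis of Flag Cubes

**Definition 3.1.** The nonzero subspaces of $k^{n+1}$ form a poset ranked by dimension. For a motivic functor $F$, set
$$T_nF(X)=\lim_{I\neq\emptyset}\pi_{I*}F(S^{U_I}\wedge X).$$
This is a motivic functor with a natural map $t\colon F\to T_nF$. Call $F$ *$n$-excisive* if $t$ is a weak equivalence. Define
$$P_nF=\operatorname{colim}_jT_n^jF,\qquad R_nF=\operatorname{fib}(F\to P_nF),\qquad D_nF=P_nR_{n-1}F,$$
where the transition maps are the $T_n^j(t)$. We abbreviate $P_n\mathrm{Id}(X)$ to $P_nX$.

These operations preserve weak equivalences and finite limits, and they commute with $\Omega^\infty_s$ and $\omega$. On spectrum-valued functors they also preserve colimits. If $F$ is $n$-excisive, then $F\simeq P_nF$.

**Definition 3.2.** A map $F\to G$ has *slope $m$* if, for each $X$ over a field, there is a constant $c$ such that the map is $(mu-c)$-connected at $\mathbb T^u\wedge X$ for all $u\geq2$. A functor $F$ has slope $m$ if $*\to F$ does.

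The map *agrees to order $n$* if there is a constant $c$ such that it is $((n+1)u-c)$-connected at every space of type $(u,u)$ over a field. This implies slope $n+1$.

**Proposition 3.3.** *If $F\to G$ has slope $n+1$, then $P_nF\to P_nG$ is a weak equivalence.*

*Proof.* By taking infinite loop spaces of all shifts and twists, we may assume that $F$ and $G$ are space-valued. If $r=\max I$, then
$$\dim \mathrm{Fl}_I+|I|-1\le r(n+1-r)+\tbinom r2+r-1\le(n+1)r-1.\tag{3.4}$$

Fix $X$ and a smooth scheme $Y$ over a field, and let $j\geq 2$. The space $T_n^jF(X)(Y)$ is a limit over tuples $(I_1,\dots,I_j)$ of nonempty sets. Each term is a space of sections over $Y\times\prod \mathrm{Fl}_{I_i}$ of a sheaf that is locally pulled back from $F(\mathbb T^u\wedge X)$, where $u=\sum\max I_i$.

Taking sections lowers connectivity by at most the dimension. Passing to the limit lowers the contribution of this term by at most $\sum(|I_i|-1)$. By (3.4), the map $T_n^jF(X)(Y)\to T_n^jG(X)(Y)$ is $(j-c-\dim Y)$-connected. Now let $j\to\infty$. ∎

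**Proposition 3.5.** *Let $E$ be a vector bundle of rank at most $n$ on a base $B$. Then the cube $I\mapsto\pi_{I*}\Sigma^\infty S^{U_I\otimes E}$ is cartesian in $\mathrm{SH}(B)$.*

*Proof.* Put $V=k^{n+1}$ and $H=V\otimes E$, and regard points of $H$ as linear maps $\varphi\colon E^\vee\to V$. Let $A_I\subset \mathrm{Fl}_I\times H$ be the open subscheme where $\operatorname{im}\varphi\not\subset U_I$.

For a subbundle $E'\subset H$, the formula $([v:t],h)\mapsto[v+th:t]$ defines a pairing
$$\frac{\mathbb P(E'\oplus1)}{\mathbb P(E')}\wedge\frac H{H\smallsetminus E'}\longrightarrow\frac{\mathbb P(H\oplus1)}{\mathbb P(H\oplus1)\smallsetminus0}.$$
It is compatible with inclusions of subbundles. After locally choosing a complement to $E'$, it becomes the standard equivalence $S^{E'}\wedge S^{H/E'}\simeq S^H$. Our cube is therefore obtained by mapping the cube $(\mathrm{Fl}_I\times H)/A_I$ into $\Sigma^\infty S^H$.

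The poset of nonzero subspaces has a greatest element, so $\operatorname{colim}_{I\neq\emptyset}\mathrm{Fl}_I\simeq*$. It remains to show that
$$\operatorname{colim}_{I\neq\emptyset}A_I\to A_\emptyset=H\smallsetminus0$$
is a stable equivalence. We use the following fact.

$(*)$ *If $0\ne L\subset V'$ are vector spaces over a field, then the poset of proper subspaces $U'$ with $U'+L=V'$ is contractible.*

To see this, map it to the poset of proper subspaces of $L$ by $U'\mapsto U'\cap L$. The target has the least element $0$. A chain is determined by its image together with a splitting of $V'/(U'\cap L)\to V'/L$, where $U'$ is its smallest member. So the map is a vector bundle torsor on each scheme of chains, and $(*)$ follows.

For $\emptyset\ne J\subset\{1,\dots,n\}$, let $A'_J\subset \mathrm{Fl}_J\times H$ be the open subscheme where the smallest subspace $U'$ satisfies $U'+\operatorname{im}\varphi=V$. Since $\varphi$ has rank at most $n$, every subspace with this property is nonzero, so these $J$ account for all such chains. Let $A_{I,J}\subset A_I\times_HA'_J$ be defined by $U_I\subset U'$.

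The maps $A'_J\to H\smallsetminus0$ and $A_{I,J}\to A_I$ are smooth. Apply $(*)$ to $V$ and to $V/U_I$, with $L$ the image of $\varphi$. By Proposition 2.2(d), the maps
$$\operatorname{colim}_JA'_J\to H\smallsetminus0,\qquad \operatorname{colim}_JA_{I,J}\to A_I$$
are stable equivalences. Finally, $A_{I,J}\to A'_J$ is the bundle of all flags of type $I$ in $U'$. Since $U'$ is a greatest element, $\operatorname{colim}_IA_{I,J}\simeq A'_J$. Computing the double colimit in both orders completes the proof. ∎

**Proposition 3.6.** *Let $N$ be a norm functor of degree $d$, and let $X$ be a space over a field.*

(a) *$\Sigma_s^\infty N(\mathbb T^u\wedge X)$ lies in $\langle0,du\rangle$.*

(b) *If $X$ has type $(s,e)$, then $\Sigma^\infty N(X)$ is $(s+(d-1)e)$-connective.*

(c) *$\Sigma^\infty N$ is $n$-excisive for $n\ge d$, and $P_n\Sigma^\infty N\simeq0$ for $n<d$.*

*Proof.* Let $N$ come from $f\colon Z\to B$, and put $E=f_*\mathcal O_Z$. Then
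$$N(S^U\wedge X)\simeq B_\sharp(S^{U\otimes E}\wedge X^{\wedge Z}),$$
naturally for inclusions of $U$. Part (a) follows by trivializing $E$ locally. The first assertion of (c) follows from Propositions 3.5 and 2.2(d). The second follows from (a) and Proposition 3.3.

For (b), write $\Sigma^\infty X=\Sigma^{s-e}\mathbb T^e\wedge M$ with $M$ very effective. The norm of $M$ is very effective, and the norm of $\mathbb T^e$ is a Thom spectrum of rank $de$. The norm of $S^1$ is the realization of a simplicial pointed scheme whose only vertex is the base point, so stably it is the suspension of a very effective spectrum. Hence $\Sigma^\infty N(X)$ is $(s-e+de)$-connective. ∎

### 3.7. Proof of convergence and of higher homotopy excision

Let $\Phi=\operatorname{fib}(\mathrm{id}\to\omega\sigma)$ on $\mathrm{SH}^s$, and let $\Theta=\operatorname{fib}(\sigma\omega\to\mathrm{id})$ on $\mathrm{SH}$. Both preserve colimits. The triangle identity gives $\sigma\Phi\simeq\Sigma^{-1}\Theta\sigma$.

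**Proposition 3.8.** *Over a field, $\Phi\langle a,w\rangle\subset\langle a-1,2w\rangle$ for $w\ge2$.*

*Proof.* Put $\Psi=\operatorname{fib}(\mathrm{id}\to\Omega_{\mathbb T}\Sigma_{\mathbb T})$. Apply Theorem 2.3 to $\Sigma^l\mathbb T^w\wedge Y_+$. The resulting fiber $G_l$ satisfies $\Sigma_s^\infty G_l\in\langle l-1,2w\rangle$. Spectrification commutes with finite limits and with $\Omega_{\mathbb T}$, so
$$\Psi(\Sigma^\infty_s\mathbb T^w\wedge Y_+)\simeq\operatorname{colim}_l\Sigma^{-l}\Sigma_s^\infty G_l.$$
Thus $\Psi\langle a,w\rangle\subset\langle a-1,2w\rangle$.

The cofiber sequence $M\to\Omega_{\mathbb T}\Sigma_{\mathbb T}M\to\Sigma\Psi M$ now shows that $\Omega_{\mathbb T}\langle a,v+1\rangle\subset\langle a,v\rangle$ for $v\ge2$. For $M\in\langle a,w\rangle$, the spectrum $\Phi M$ has an exhaustive filtration with quotients $\Omega^i_{\mathbb T}\Psi\Sigma^i_{\mathbb T}M$. These lie in $\langle a-1,2w+i\rangle\subset\langle a-1,2w\rangle$. ∎

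**Proposition 3.9.** *The functor $\omega\Sigma^\infty$ is built from the functors $\Sigma_s^\infty N$, where $N$ is a norm functor. The functor $\Theta\Sigma^\infty$ is built from the $\Sigma^\infty N$ with $N$ of degree at least two.*

*Proof.* We use the model of Theorem 2.5 and Remark 2.7. In the first two steps we regard this model as a functor of an *unpointed* smooth $S$-scheme $Y$. All auxiliary choices are made over $k$, so the constructions are natural in $Y$ and $S$.

*Step 1: reduction to Weil restrictions.* For an $E_\infty$-space $M$, the spectrum $B^\infty M$ is the coend of $\Sigma^\infty_+M^r\wedge\mathbb S^{\oplus r}$ over the Lawvere theory of $E_\infty$-spaces. Our functor is therefore built from the functors $Y\mapsto\Sigma_s^\infty \mathrm{Corr}^{\rm fr}_S(-,Y)^r_+$.

Write the presheaf $\mathrm{Corr}_k^{\rm fr}(-,\operatorname{Spec}k)^r$ as a colimit of smooth $k$-schemes $B$. Each $B$ carries a finite flat scheme $Z$, the disjoint union of the $r$ given ones. A framed correspondence to $Y$ is a framed correspondence to the point together with a map from its support to $Y$. By universality of colimits, $\mathrm{Corr}_S^{\rm fr}(-,Y)^r$ is the colimit of the schemes $\mathrm{Hom}_B(Z,Y)$.

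*Step 2: reduction to étale covers.* Fix a finite flat map $Z\to B$. By generic smoothness, generic flatness and noetherian induction, $B$ has a finite filtration by open subschemes whose successive differences $B_\alpha$ have the following properties:

- $B_\alpha$ is smooth and connected;
- the reduction of $Z_\alpha=Z\times_BB_\alpha$ is étale over $B_\alpha$;
- every $\mathcal O_{Z_\alpha}/\mathcal I^i$ is flat over $B_\alpha$, where $\mathcal I$ is the nilradical.

The scheme $\mathrm{Hom}_B(Z,Y)$ is smooth over $B\times S$. Pull the filtration back to it. By homotopy purity [MV, §3, 2.23], the successive quotients are the Thom spaces of the normal bundles $\nu_\alpha$ of the $B_\alpha$, pulled back to $\mathrm{Hom}_{B_\alpha}(Z_\alpha,Y)$. This identification is natural in $Y$, since deformation to the normal cone is.

Because $Y$ is smooth, the restriction map
$$\mathrm{Hom}_{B_\alpha}(Z_\alpha,Y)\to \mathrm{Hom}_{B_\alpha}(Z_{\alpha}^{\rm red},Y)$$
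is a composite of vector bundle torsors, one for each $\mathcal I^i/\mathcal I^{i+1}$. It is thus a motivic equivalence, as are its base changes. Each Thom space is therefore the cofiber of
$$\mathrm{Hom}_{\nu_\alpha\smallsetminus0}(Z^{\rm red}_\alpha,Y)_+\to \mathrm{Hom}_{\nu_\alpha}(Z^{\rm red}_\alpha,Y)_+.$$
So our functor is built from functors $\Sigma^\infty_s\mathrm{Hom}_B(Z,Y)_+$ with $Z\to B$ finite étale.

*Step 3: pointed maps.* The pointed functor is recovered from the unpointed functor $G$ as $Y_+\mapsto\operatorname{cofib}(G(S)\to G(Y\amalg S))$. For $Z$ étale,
$$\mathrm{Hom}_B(Z,Y\amalg S)=\coprod_{c\subset Z}\mathrm{Hom}(c,Y),$$
where $c$ ranges over the finite étale $B$-scheme of subsets of $Z$. A pointed map can only shrink $c$, so the filtration by $|c|$ is natural in pointed maps. Its quotients for $|c|\geq1$ are norm functors. This proves the first assertion.

*Step 4.* It follows that $\Theta\Sigma^\infty\simeq\operatorname{cofib}(\Sigma^\infty\to\sigma\omega\Sigma^\infty)$ is built from the $\Sigma^\infty N$. By Proposition 3.8 it has slope two, so it is weakly equivalent to $R_1(\Theta\Sigma^\infty)$. By Proposition 3.6(c), $R_1$ kills the generators of degree one and fixes the others. ∎

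**Definition 3.10.** An $\mathrm{SH}$-valued motivic functor is *admissible* if it is built from the functors $\Sigma^{1-d}\Sigma^\infty N$, where $d\ge1$ varies and $N$ is a norm functor of degree $d$.

**Proposition 3.11.** *Let $E$ be admissible.*

(a) *$P_nE$, $R_nE$ and $D_nE$ are built from the generators of degree $\le n$, $>n$ and $=n$, respectively. In particular, $P_nE$ is $n'$-excisive for all $n'\geq n$.*

(b) *If $X$ has type $(s,e)$, then $R_nE(X)$ is $(s+n(e-1))$-connective.*

(c) *$\Sigma^{-1}\Theta E$ is admissible.*

*Proof.* Each statement reduces to the generators. Part (a) is Proposition 3.6(c). A generator of degree $d$ is $(s+(d-1)(e-1))$-connective at $X$ by Proposition 3.6(b), which gives (b).

By Proposition 3.9, $\Sigma^{-1}\Theta$ takes a generator of degree $d$ to a functor built from the $\Sigma^{-d}\Sigma^\infty N'N$ with $N'$ of degree $d'\ge2$. Since $-d\ge1-d'd$, these are admissible. ∎

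We next resolve the identity, first by $S^1$-spectra and then by $\mathbb P^1$-spectra. Let $P_m^{\rm top}$ be the $m$th stage of the classical Taylor tower of the identity. Its derivative $\partial_m^{\rm top}$ is $(1-m)$-connective [J]. Define motivic functors
$$F_m(X)=L_{\rm mot}\bigl(Y\mapsto P_m^{\rm top}(X(Y))\bigr),\qquad E_m(X)=(\partial^{\rm top}_m\wedge\Sigma^\infty_sX^{\wedge m})_{h\Sigma_m},$$
using ordinary smash powers and ordinary homotopy orbits. Put $E_m^i=\Phi^iE_m$, so that there are fiber sequences
$$E_m^{i+1}\to E_m^i\to\omega\sigma E_m^i.$$

**Proposition 3.12.** *Let $X$ have type $(s,e)$ over a field.*

(a) *The natural sequence $F_m(X)\to F_{m-1}(X)\to\Omega_s^\infty\Sigma E_m(X)$ is a fiber sequence, and $X\to F_m(X)$ is $(s+m(s-1))$-connected.*

(b) *$E_m^i(X)$ lies in $\langle1-m-i,\,2^ime\rangle$.*

(c) *The functors $\sigma E_m^i$ are admissible.*

*Proof.* Before motivic localization, (a) holds on stalks by [G2] and [G3, 1.13, 2.2]. The base spaces of the fiber sequences involved are simply connected, so Proposition 2.2(c) applies. The same proposition, applied to deloopings, shows that $L_{\rm mot}$ commutes with $\Omega^\infty_s$ on connected sheaves of spectra. This gives (a).

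Part (b) is clear for $i=0$ and follows in general from Proposition 3.8. The functor $\sigma E_m$ is built from $\Sigma^{1-m}\Sigma^\infty X^{\wedge m}$, so (c) follows from Proposition 3.11(c). ∎

**Definition 3.13.** Let $\mathcal G_n$ be the smallest class of space-valued motivic functors such that:

1. $\Omega^\infty\Sigma^cE\in\mathcal G_n$ for every admissible $E$ and every $c\in\mathbb Z$;
2. the fiber of a map between members of $\mathcal G_n$ is a member;
3. if $F\to G$ agrees to order $n$ and $G\in\mathcal G_n$, then $F\in\mathcal G_n$.

**Proposition 3.14.** *The identity belongs to $\mathcal G_n$ for every $n$. If $F\in\mathcal G_n$, then $P_nF$ is $n'$-excisive for all $n'\ge n$.*

*Proof.* The functor $\Omega_s^\infty\Sigma(E_m/E_m^i)$ is obtained by iterated fibers from functors of the kind in (1). For $2^i>n$, the map $E_m\to E_m/E^i_m$ agrees to order $n$ by Proposition 3.12(b). Thus $\Omega_s^\infty\Sigma E_m\in\mathcal G_n$.

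By Proposition 3.12(a) and induction, every $F_m$ lies in $\mathcal G_n$. So does the identity, since $\mathrm{Id}\to F_n$ agrees to order $n$.

The second assertion holds in case (1) by Proposition 3.11(a). It is preserved by (2), and by (3) in view of Proposition 3.3. ∎

**Theorem 3.15 (Theorem 1.4 restated).** *The $P_nX$ form a natural tower under $X$ with $P_1X\simeq QX$. If $X$ has type $(s,e)$, then $X\to P_nX$ is $(s+n(e-1))$-connected and $X\simeq\lim_nP_nX$.*

*Proof.* By Proposition 3.14, $P_{n-1}\mathrm{Id}$ is $n$-excisive. The maps of the tower are
$$P_n\mathrm{Id}\to P_nP_{n-1}\mathrm{Id}\simeq P_{n-1}\mathrm{Id},$$
and their fibers are the $D_n\mathrm{Id}$. The map $\mathrm{Id}\to Q$ agrees to order one by Propositions 3.12(a) and 3.8, and $Q$ is $1$-excisive by Proposition 3.6(c). Hence $P_1\mathrm{Id}\simeq Q$.

Let $X$ have type $(s,e)$ and put $\gamma=s+n(e-1)$. For large $i$, the functor $E^i_m$ has slope $n+1$ and $E^i_m(X)$ is $\gamma$-connective. So $R_nE^i_m(X)\simeq E_m^i(X)$ is $\gamma$-connective. Each $\omega R_n\sigma E^i_m(X)$ is $\gamma$-connective by Proposition 3.11(b). Downward induction on $i$ shows that $R_nE_m(X)$ is $\gamma$-connective.

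Induction on $m$, using the fiber sequences
$$\Omega_s^\infty R_nE_m(X)\to R_nF_m(X)\to R_nF_{m-1}(X),$$
now shows that $R_nF_m(X)$ is $\gamma$-connective. The spectra $P_nE_m(X)$ are connected, being cofibers of maps between connected spectra. The corresponding sequences for $P_n$ therefore show that $P_nF_m(X)$ is connected. Hence $F_m(X)\to P_nF_m(X)$ is $\gamma$-connected.

Take $m=n$. The map $X\to F_n(X)$ is $\gamma$-connected because $s\ge e$, and $P_n\mathrm{Id}\simeq P_nF_n$. So $X\to P_nX$ is $\gamma$-connected. The statement about the limit follows from Proposition 2.2(b). ∎

In particular, $\mathrm{Id}\to P_n\mathrm{Id}$ agrees to order $n$ and has an $n$-excisive target. By Proposition 3.3, these two properties determine $P_n\mathrm{Id}$ up to weak equivalence.

**Theorem 3.16 (Theorem 1.3 restated).** *If $X$ has type $(s,e)$, then $X\to T_n\mathrm{Id}(X)$ is $(s+n(e-1))$-connected.*

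*Proof.* Put $R=R_n\mathrm{Id}$ and $\gamma=s+n(e-1)$. The space $\mathbb T^r\wedge X$ has type $(s+r,e+r)$, so $R(\mathbb T^r\wedge X)$ is $(\gamma+(n+1)r)$-connective. By (3.4), the sections of $T_nR(X)$ over every field are $(\gamma+1)$-connective. Hence $T_nR(X)$ is $(\gamma+1)$-connective.

Since $P_n\mathrm{Id}$ is $n$-excisive, there is a fiber sequence $T_nR(X)\to T_n\mathrm{Id}(X)\to P_nX$. So $T_n\mathrm{Id}(X)$ is connected. Moreover, the fiber of $X\to T_n\mathrm{Id}(X)$ is that of $R(X)\to T_nR(X)$, which is $\gamma$-connective. ∎

### 3.17. Proof of the formula for the layers

Fix $n\ge2$ and a finite étale cover $Z\to S$ of degree $n$. We use set-theoretic language for the finite étale schemes derived from $Z$.

Let $\Pi$ be the poset of partitions of $Z$, with arrows from coarser partitions to finer ones. The one-block partition $\hat1$ is initial, and the discrete partition $\hat0$ is terminal. We rank $\Pi\smallsetminus\hat1$ by the number of blocks. In these terms, $\partial_Z$ is the total fiber of the diagram whose value is the sphere spectrum at $\hat0$ and zero elsewhere. In particular, it is a finite extension of spectra $\Sigma^{-j}\Sigma^\infty A_+$ with $A$ finite étale and $j\le n-1$.

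**Definition 3.18.** Let $\widetilde\Pi$ be the poset of pairs $(\lambda,b)$, where $b$ is a block of $\lambda$. There is an arrow $(\lambda,b)\to(\lambda',b')$ when $\lambda'$ refines $\lambda$ and $b'\subset b$. The collapse maps make $(\lambda,b)\mapsto b_+\wedge X$ a diagram on $\widetilde\Pi$. Its pushforward to $\Pi$ is the diagram of Weil restrictions
$$X_\lambda=\prod_{b\in\lambda}b_+\wedge X.$$
For a motivic functor $F$, set
$$CF(X)=\operatorname{tfib}_{\widetilde\Pi}F(b_+\wedge X),\qquad C'F(X)=\operatorname{tfib}_\Pi F(X_\lambda).$$

The functor $CF$ serves as the $n$th cross effect twisted by $Z$. The fold map $Z_+\wedge X\to X$ induces $CF\to F$, and by construction $C\,\mathrm{Id}=C'\mathrm{Id}$.

Both constructions are natural in $(S,Z)$, preserve finite limits, and commute with $\Omega^\infty$. On spectrum-valued functors they preserve colimits. When $S=\operatorname{Spec}\kappa$, they preserve weak equivalences and produce motivic functors over the ground field $\kappa$, to which all the preceding results apply.

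**Proposition 3.19.** *Let $\Lambda\subset\Pi$ be an open and closed subposet that is closed under coarsening, and let $M\in\mathrm{SH}(S)$. Let $M_\Lambda$ be the diagram equal to $M$ on $\Lambda$ and zero elsewhere. Let $M^\Lambda$ be zero on $\Lambda$ and $M$ elsewhere. If $\Lambda$ is empty or $|\Lambda\smallsetminus\hat1|$ is contractible, then both diagrams have zero total fiber.*

*Proof.* If $\Lambda$ is nonempty, then $\operatorname{tfib}M_\Lambda$ is the fiber of $M\to\mathrm{Hom}(|\Lambda\smallsetminus\hat1|_+,M)$, which vanishes. This applies in particular to $\Lambda=\Pi$, because $\hat0$ is terminal. Now use the fiber sequence $M^\Lambda\to M_\Pi\to M_\Lambda$. ∎

**Proposition 3.20.** *Let $N=N_{Z'/B}$ be a norm functor, and let $\mathrm{Sur}(Z',Z)$ be the finite étale $(B\times S)$-scheme of surjections $Z'\to Z$. Then, naturally in $(S,Z)$,*
$$C(\Sigma^\infty N)(X)\simeq\Sigma^\infty\mathrm{Sur}(Z',Z)_\sharp X^{\wedge Z'}.$$
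*The map to $\Sigma^\infty N(X)$ is induced by projection to $B\times S$.*

*Proof.* We have $N(b_+\wedge X)=\mathrm{Hom}(Z',b)_\sharp X^{\wedge Z'}$. By Proposition 2.2(d), we may compute the total fiber over the scheme of all maps $\varphi\colon Z'\to Z$. There the diagram has value $X^{\wedge Z'}$ when $\operatorname{im}\varphi\subset b$, and zero otherwise.

Its cube is that of $(X^{\wedge Z'})_\Lambda$, where $\Lambda$ consists of the partitions in which $\operatorname{im}\varphi$ lies in one block. If $\varphi$ is surjective, then $\Lambda=\{\hat1\}$, and the total fiber is $X^{\wedge Z'}$. Otherwise $\Lambda\smallsetminus\hat1$ has a terminal element, whose blocks are $\operatorname{im}\varphi$ and singletons, and the total fiber vanishes. ∎

**Proposition 3.21.**

(a) *Naturally in $(S,Z)$, we have $C'(\Sigma^\infty)(X)\simeq\partial_Z\wedge X^{\wedge Z}$.*

(b) *Over a field, $C'(\Sigma^\infty N)$ has slope $n+1$ for every norm functor $N$ of degree at least two.*

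(c) *Over a field, if $F\to G$ agrees to order $n$, then $CF\to CG$ and $C'F\to C'G$ have slope $n+1$.*

*Proof.* Call a subset of $Z$ *$\lambda$-transversal* if it meets each block of $\lambda$ at most once. For $X=Y_+$, a point of $X_\lambda$ other than the base point is a nonempty $\lambda$-transversal subset $c$ together with a map $c\to Y$. The maps $X_\lambda\to X_{\lambda'}$ are the inclusions.

Let $N=N_{Z'/B}$ have degree $d\geq1$. A point of $N(X_\lambda)$ other than the base point consists of a point of $B$, a family $(c_z)_{z\in Z'}$ of nonempty $\lambda$-transversal subsets, and a map from $c=\coprod_zc_z$ to $Y$. Filter by $m=|c|$. This finite filtration is natural in $\lambda$ and in pointed maps of $Y_+$, so after $\Sigma_s^\infty$ it extends to all $X$ by Remark 2.7.

Let $B_m$ be the finite étale $(B\times S)$-scheme of all families of nonempty subsets of total size $m$. The $m$th quotient of the filtration is the diagram
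$$(B_m)_\sharp(X^{\wedge c})^\Lambda,$$
where $\Lambda$ consists of the partitions for which some $c_z$ is not transversal.

Let $\mu$ be the finest partition in which each $c_z$ lies in one block. It has at least $n-\sum_z(|c_z|-1)=n-m+d$ blocks. Suppose that $m<n+d-1$, so that $\mu\ne\hat1$. If every $c_z$ is a singleton, then $\Lambda$ is empty. Otherwise $\mu\in\Lambda$, and for every $\lambda\in\Lambda$ the common refinement $\lambda\wedge\mu$ lies in $\Lambda$. The zigzag
$$\lambda\to\lambda\wedge\mu\leftarrow\mu$$
then contracts $\Lambda\smallsetminus\hat1$. By Proposition 3.19, only the quotients with $m\ge n+d-1$ contribute to the total fiber.

If $d\ge2$, these contributions are finite limits of suspension spectra of norm functors of degree at least $n+1$. This gives (b). If $N=\mathrm{Id}$, only $c=Z$ contributes, and it is transversal only for $\hat0$. This gives (a).

For (c), take $X=\mathbb T^u\wedge X'$. Then $b_+\wedge X$ has type $(u,u)$. So does $X_\lambda$: it is $u$-connective by Proposition 2.2(e), and $\Sigma_s^\infty X_\lambda\in\langle0,u\rangle$ by the filtration above and Proposition 3.6(a). Finite étale pushforward preserves connectivity, and a total fiber lowers it by a fixed amount. ∎

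**Proposition 3.22.** *Over a field, the map $C\,\mathrm{Id}=C'\mathrm{Id}\to C'Q$ induces a weak equivalence*
$$D_nC\,\mathrm{Id}(X)\simeq\Omega^\infty(\partial_Z\wedge X^{\wedge Z}).$$

*Proof.* We claim that $P_jC'F\to P_jC'P_1F$ is a weak equivalence for all $F\in\mathcal G_n$ and all $j\le n$.

If $E$ is admissible, then $R_1E$ is built from generators of degree at least two. So $P_jC'R_1E\simeq0$ by Proposition 3.21(b). This proves the claim in case (1) of Definition 3.13. Both sides preserve fibers, which handles (2). Both sides invert maps that agree to order $n$, by Propositions 3.3 and 3.21(c), which handles (3).

Apply the claim to $\mathrm{Id}$ and $Q$. Since $P_1\mathrm{Id}\simeq P_1Q$, the map $C'\mathrm{Id}\to C'Q$ is inverted by $P_n$ and $P_{n-1}$, and hence by $D_n$. Finally, $C'Q(X)\simeq\Omega^\infty(\partial_Z\wedge X^{\wedge Z})$ by Proposition 3.21(a). The spectrum here is built from generators of degree $n$, so $D_n$ leaves it unchanged. ∎

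It remains to recover the layer from its cross effect. Let $\mathcal L_n$ be the closure, under fibers and weak equivalences, of the functors $\Omega^\infty M$, where $M$ is a shift of a functor built from the $\Sigma^\infty N$ with $N$ of degree $n$. Its members have slope $n$. For a space-valued functor $G$, put $\mathbb LG=P_n(\Sigma^\infty G)$.

**Proposition 3.23.**

(a) *$\mathbb L$ preserves fiber sequences of members of $\mathcal L_n$.*

(b) *For $M$ as above, the counit induces $\mathbb L\Omega^\infty M\simeq M$.*

(c) *For $G\in\mathcal L_n$, the natural map $G\to\Omega^\infty\mathbb LG$ is a weak equivalence.*

*Proof.* For a fiber sequence $G'\to G\to G''$ of $m$-connective spaces with $m\geq 2$, the map $G/G'\to G''$ is $2m$-connected by the classical dual Blakers–Massey theorem. Apply this on stalks and use Proposition 2.2(c). For members of $\mathcal L_n$, it follows that $\Sigma^\infty G/\Sigma^\infty G'\to\Sigma^\infty G''$ has slope $2n\ge n+1$. This gives (a).

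For (b), factor the counit as $\Sigma^\infty\Omega^\infty M\to\sigma\omega M\to M$. The first map has slope $2n$, by the classical Freudenthal theorem on stalks. The fiber of the second is $\Theta M$. By Proposition 3.9 it is built, up to a shift, from norm functors of degree at least $2n$. So $P_n$ inverts both maps.

Part (c) follows from (a) and (b) by induction over $\mathcal L_n$. ∎

For $X$ over $k$, the spectra $\mathbb LD_nCF(X)$ form an object of $\mathrm{SH}(\mathfrak B)$ as $(S,Z)$ varies. The map $CF\to F$ gives, by adjunction, an assembly map
$$\alpha_F\colon\bigl(\mathbb LD_nCF(X)\bigr)_{\mathbf h\Sigma_n}\to\mathbb LD_nF(X).$$

**Proposition 3.24.** *Let $F\in\mathcal G_n$. Then $D_nF$ lies in $\mathcal L_n$, as does $D_nCF$ at every pair $(\operatorname{Spec}\kappa,Z)$. Moreover, $\alpha_F$ is an equivalence.*

*Proof.* The three assertions together pass to fibers, by Propositions 3.23(a) and 2.10 and the exactness of $(-)_{\mathbf h\Sigma_n}$. They pass across maps that agree to order $n$, by Propositions 3.3, 3.21(c) and 2.10. So it suffices to treat $F=\Omega^\infty\Sigma^cE$ with $E$ admissible.

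The two membership assertions then follow from Propositions 3.20 and 3.6(c). By Proposition 3.23(b), $\alpha_F$ is a shift of
$$(D_nCE(X))_{\mathbf h\Sigma_n}\to D_nE(X).$$
Both sides preserve colimits and weak equivalences in $E$. We may therefore take $E=\Sigma^\infty N_{Z'/B}$, of degree $d$. If $d\ne n$, both sides vanish by Propositions 3.20 and 3.6(c).

If $d=n$, let $g\colon B\to\mathfrak B$ classify $Z'$. Then $\mathrm{Sur}(Z',Z)=\mathrm{Iso}(Z',Z)=B\times_{\mathfrak B}S$. Proposition 3.20 identifies $CE(X)$ with $g_\sharp\Sigma^\infty X^{\wedge Z'}$, and it identifies the assembly map with the canonical equivalence $(g_\sharp-)_{\mathbf h\Sigma_n}\simeq B_\sharp$. ∎

**Theorem 3.25 (Theorem 1.5 restated).** *The fiber of $P_nX\to P_{n-1}X$ is naturally equivalent to $\Omega^\infty\bigl((\partial_n\wedge X^{\wedge n})_{\mathbf h\Sigma_n}\bigr)$.*

*Proof.* The fiber is $D_n\mathrm{Id}(X)$. By Propositions 3.14, 3.24 and 3.23(c),
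$$D_n\mathrm{Id}(X)\simeq\Omega^\infty\mathbb LD_n\mathrm{Id}(X)\simeq\Omega^\infty\Bigl(\bigl(\mathbb LD_nC\,\mathrm{Id}(X)\bigr)_{\mathbf h\Sigma_n}\Bigr).$$
Propositions 3.22 and 3.23(b) connect $\mathbb LD_nC\,\mathrm{Id}(X)$ with $\partial_Z\wedge X^{\wedge Z}$ by maps that are natural in $(S,Z)$ and are equivalences over fields. By Proposition 2.10, they are equivalences over $\mathfrak B$. ∎

*Proof of Corollary 1.6.* Take the spectral sequence of homotopy sheaves of the tower. Theorem 1.5 identifies its first page, and Theorem 1.4 gives convergence.

By Definition 2.9 and the description of $\partial_Z$ in 3.17, $\mathbb D_nX$ is obtained by colimits and extensions from spectra $\Sigma^{1-n}\Sigma^\infty N(X)$ with $N$ of degree $n$. Proposition 3.6(b) gives the vanishing range. Since norms are defined on $\mathrm{SH}$, the spectrum $\mathbb D_nX$ depends only on $\Sigma^\infty X$. The last assertion follows from Theorem 1.4 and Proposition 2.2(b). ∎
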